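\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Order and membership for matrix groups over finite fields in deterministic polynomial time}
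\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the order of a subgroup $G$ of $\GL_n(q)$, given by generators, can be computed, and membership in $G$ decided, in deterministic polynomial time, with oracles for discrete logarithms and for factorising polynomials. There is no restriction on $n$, on $q$ or on the composition factors of $G$. The best previous algorithms are randomised and exclude either characteristic $2$ or four families of composition factors. Discrete logarithms are not needed to name the nonabelian composition factors of $G$, or to decide whether $G$ contains $\SL_n(q)$. No oracle is needed if the primes dividing $q|G|$ are polynomially bounded. Two main ingredients are a generation theorem for classical groups, in which random elements are replaced by members of an explicit list, and a computation of the unipotent radical that needs neither constructive recognition nor short presentations.
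\end{abstract}

\section{Introduction}\label{sec:intro}

Estimates for the probability of generating a classical group, such as those of Praeger, Seress and Yal\c{c}\i nkaya \cite{PSY} and of Glasby, Niemeyer and Praeger \cite{GNP}, are made in order to justify algorithms for matrix groups (see \cite{DLLO}). The aim behind these algorithms is to find the order of a group $G=\la X\ra\le\GL_n(q)$, and to decide membership in it, in time polynomial in the input length $|X|n^2\log q$. Throughout, $q$ is a power of the prime $p$. Even for diagonal matrices one meets unsolved problems of computational number theory, and it is customary to hand these to oracles.

\begin{definition}\label{def:oracles}{\rm
The \emph{factorisation oracle} factorises polynomials in one variable over finite fields of characteristic $p$. The \emph{logarithm oracle}, given such a field, supplies a primitive element and discrete logarithms to that base.}
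\end{definition}

Deterministic algorithms are known for soluble groups, by work of Luks \cite{Luks}, and for groups whose nonabelian composition factors are bounded, by work of Miyazaki \cite{Miy}. They run in polynomial time when the primes other than $p$ that divide $|G|$ are small. For general groups the algorithms are randomised. Babai, Beals and Seress \cite{BBS} solved both problems in randomised polynomial time for odd $q$, with oracles for discrete logarithms and integer factorisation. Holt, Leedham-Green and O'Brien \cite{HLO} gave a Las Vegas algorithm, also with oracles, for groups having no composition factor of type ${}^2B_2$, ${}^2G_2$, ${}^2F_4$ or ${}^3D_4(2^e)$. We remove both the exceptions and the randomness.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm, using the factorisation and logarithm oracles, which takes $X\subseteq\GL_n(q)$ and $g\in\GL_n(q)$, computes $|\la X\ra|$, and decides whether $g\in\la X\ra$.
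\end{theorem}

It is natural to ask how much can be done without logarithms.

\begin{problem}\label{problem}
Given $G=\la X\ra\le\GL_n(q)$, and using neither random choices nor the logarithm oracle,
\begin{itemize}
\item[(i)] decide whether $G$ contains $\SL_n(q)$;
\item[(ii)] name the nonabelian composition factors of $G$;
\item[(iii)] find $|G|$ and decide membership when $|G|$ has only small prime divisors.
\end{itemize}
\end{problem}

Part (i) is the deterministic form of Neub\"user's question, which Neumann and Praeger \cite{NP} answered with a Monte Carlo algorithm. Monte Carlo methods for (ii) go back to Babai and Beals \cite{BB}. Part (iii) asks for Luks's theorem without solubility.

\begin{theorem}\label{thm:names}
Parts (i) and (ii) of Problem~$\ref{problem}$ can be solved in deterministic polynomial time using only the factorisation oracle.
\end{theorem}

\begin{theorem}\label{thm:small}
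Without any oracle, $|G|$ can be computed and membership in $G$ decided in deterministic time polynomial in the input length and the largest prime divisor of $p|G|$.
\end{theorem}

\begin{corollary}\label{cor:np}
Membership, and verification of the order, for matrix groups over finite fields lie in $\mathrm{NP}\cap\mathrm{coNP}$.
\end{corollary}

\begin{remark}\label{rem:main}{\rm
(a) Berlekamp's algorithm \cite{Ber} replaces the factorisation oracle at the cost of a factor polynomial in $p$. A recent preprint \cite{OAI} gives deterministic polynomial-time factorisation for all $p$, and with it this oracle can be deleted from our statements. Our proofs do not use that preprint.

(b) Babai and Szemer\'edi \cite{BS} proved that membership lies in NP, and reduced Corollary~\ref{cor:np} to the existence of short presentations for simple groups. The constructions in \cite{BGKLP,HS} leave out the groups ${}^2G_2(q)$. We use a weaker kind of presentation, which is easy to construct for all types.

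(c) The algorithm writes each member of $G$ as a straight-line program in a new generating set that it constructs. Unlike the algorithms of \cite{BBS,HLO}, it does not write members in terms of $X$.

(d) The proofs depend on the classification of finite simple groups. The exponents in the running times are very large, and we make no claim of practicality.}
\end{remark}

\subsection{Proof strategy}

The usual method finds a simple quotient, writes its standard generators as words in $X$, and evaluates a presentation to reach the kernel. Finding these words is the main use of random elements. For a large group of Lie type in characteristic $p$ we never look for them. Instead we obtain the standard generators as matrices, by solving equations. This determines $G/O_p(G)$. We then recover $O_p(G)$ one layer at a time, starting from a known overgroup and shrinking it by linear algebra until it equals the group generated by $X$.

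Each remaining simple group has a permutation action of polynomial degree, which we must find. For a classical group in characteristic $\ell$ we enlarge an $\ell$-subgroup repeatedly, using members of an explicit list. When it stops growing, it generates, together with boundedly many members of the list, a proper subgroup of polynomial index. The proof counts overgroups in the classes of Aschbacher \cite{Asch}, as in \cite{PSY}.

Section~\ref{sec:pre} collects the tools, and Section~\ref{sec:red} reduces the problem to almost simple groups. Alternating groups, and groups of Lie type in characteristic $p$, are treated in Sections~\ref{sec:alt} and~\ref{sec:lie}. Soluble normal subgroups are handled in Section~\ref{sec:sol}, and the remaining classical groups in Section~\ref{sec:good}. The theorems are proved in Section~\ref{sec:proof}.

\section{Preliminary results}\label{sec:pre}

Groups act on the right, and words are stored as straight-line programs. \emph{Bounded} means bounded by an absolute constant, and $c$ denotes a sufficiently large such constant, not always the same. \emph{We can find} refers to a deterministic polynomial-time algorithm with the factorisation oracle. Uses of the logarithm oracle are always mentioned. An algorithm proved correct under some hypothesis is run with a time limit, so it may be tried on any input. An action of a matrix group is \emph{known} if its degree is polynomial and we can compute the permutation induced by any element, given as a matrix.

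We use the following freely.
\begin{itemize}
\item We can construct field extensions of polynomial degree \cite{Shoup}. We can find the radical of a matrix algebra, and an explicit Wedderburn decomposition of the quotient \cite{Ronyai}. Hence we can find the composition factors of a module and the homogeneous components of its socle.
\item We can enumerate an orbit of polynomial size, and find Schreier generators for a stabiliser. For a permutation group we can find the order, a presentation, words for given elements, the composition factors and their names, and Sylow subgroups \cite{Seress,Kantor}. The presentation gives normal generators for the kernel of a known action.
\item Given a module for a group $A$ and $a\in A$, we can find conjugates of $a$ whose matrices span the same space as those of all its conjugates. We call this \emph{spinning}. These conjugates generate a group with the same enveloping algebra as $\la a^A\ra$.
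\end{itemize}

Our substitute for random elements comes from Rozenman and Vadhan \cite{RV}.

\begin{lemma}\label{lem:list}
Given $A=\la X\ra$ and $m$, we can construct, with a number of group operations polynomial in $|X|$ and $m$, a list $Y$ of elements of $A$ with the following properties. If $H\le A$ has index at most $m$, then $Y\cap H$ generates $H$, and the proportion of $Y$ in each right coset of $H$ lies between $\frac12|A:H|^{-1}$ and $\frac32|A:H|^{-1}$.
\end{lemma}

\begin{proof}
The walk on the cosets of $H$ defined by $X\cup X^{-1}\cup\{1\}$ has spectral gap at least $(m|X|)^{-c}$. Derandomised squaring replaces a list by the products $yy'$, taken over the edges of an explicit expander on its index set. This operation does not depend on $H$. By \cite{RV}, iterating it gives a list $Y_0$ of polynomial length whose walk has norm at most $1/(2m)$ on the functions of mean zero. So $Y_0$ is distributed as required, and in particular it contains a transversal. The list $Y=Y_0XY_0^{-1}$ is also distributed as required, and contains Schreier generators for $H$.
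\end{proof}

\begin{lemma}\label{lem:few}
Consider polynomials of polynomial degree, in a bounded number of variables, over a finite field $F$.
\begin{itemize}
\item[(a)] We can eliminate quantifiers over $\overline F$ from formulae built from such polynomials, decompose algebraic sets into irreducible components, and find a point of a non-empty constructible set over an extension of polynomial degree.
\item[(b)] Suppose that a property of points can be tested by a bounded number of successive operations of linear algebra on matrices whose entries are such polynomials. Then we can find a point with this property, if one exists.
\end{itemize}
\end{lemma}

\begin{proof}
For (a) see \cite{Heintz,CG}. For (b), run the test at the generic point of an irreducible variety. Its outcome is valid wherever the minors used as pivots do not vanish, and so outside a hypersurface of polynomial degree. Repeat with the components of the intersection with this hypersurface. Starting from affine space, the recursion has bounded depth.
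\end{proof}

\section{Stabilisers of direct sum and tensor decompositions}\label{sec:red}

Let $V$ be an $n$-dimensional space over a finite field $F$ of characteristic $p$, and let $A\le\PGL(V)$ be absolutely irreducible. It acts faithfully on $\End(V)$ by conjugation. A \emph{reduction} is one of the following, with $k\ge2$:
\begin{itemize}
\item a decomposition $V\otimes F'=V_1\oplus\dots\oplus V_k$, where $[F':F]\le k$, whose summands are permuted by $A$;
\item a decomposition $V=V_1\otimes\dots\otimes V_k$, where $\dim V_i\ge2$, such that $A$ permutes the algebras $\End(V_i)$.
\end{itemize}
In either case the stabiliser of $V_i$ induces an absolutely irreducible subgroup $A_i$ of $\PGL(V_i)$. An $A$-invariant subalgebra strictly between $F$ and $\End(V)$ is semisimple, and yields a reduction. Indeed, if its centre is larger than $F$ we split the centre, and otherwise the subalgebra is a tensor factor of $\End(V)$.

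A \emph{reduction tree} has root $(A,V)$, and a node with a reduction has one child $(A_i,V_i)$ for each orbit on the $V_i$. The product of the orbit lengths along a branch is at most $n$, so the number of Schreier generators stays polynomial. By induction, all fields in the tree lie in an extension $F'$ of degree at most $n$.

The images under $A$ of the terminal spaces, each labelled with the summands and factors leading to it, are the \emph{leaves}. There are at most $n$ of them. Expanding all the reductions writes $V\otimes F'$ as a direct sum of \emph{blocks}, each a tensor product of leaves. The group $A$ permutes the leaves and the blocks.

For each homogeneous component of the socle of $\End(V)/F$, call the subalgebra generated by its preimage a \emph{candidate}. We can compute the candidates. They are $A$-invariant and larger than $F$.

\begin{lemma}\label{lem:cand}
If $1\ne N\trianglelefteq A$ and $N$ is not absolutely irreducible, then some candidate is centralised by $O^p(N)$. This candidate is a proper subalgebra.
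\end{lemma}

\begin{proof}
By Clifford's theorem the fixed algebra of $N$ in $\End(V)$ is larger than $F$. So $N$ acts trivially on some simple submodule of $\End(V)/F$, and therefore on the homogeneous component containing it. Then $O^p(N)$ acts trivially on the preimage. Finally $O^p(N)\ne1$, because $O_p(A)=1$.
\end{proof}

\begin{proposition}\label{prop:red}
If $n>1$ then we can find a reduction, or find a known faithful action of $A$, or conclude that $A$ is almost simple with absolutely irreducible socle.
\end{proposition}

\begin{proof}
We may suppose that no candidate is proper. Then a minimal normal subgroup $M$ of $A$ is absolutely irreducible. If $M$ is abelian, then $|M|=n^2$, $p\nmid n$, and lifts of the elements of $M$ form a basis of $\End(V)$ affording distinct characters of $M$. Otherwise $M=T_1\times\dots\times T_k$ with the $T_j$ simple, and $V=V_1\otimes\dots\otimes V_k$ accordingly. In both cases $C_A(M)\le M$. So an action of $A$ is faithful as soon as $M$ acts nontrivially.

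Take one simple submodule of $\End(V)/F$ of each isomorphism type, and extend scalars to obtain an absolutely irreducible submodule $S$ of it. For each $S$, build a reduction tree using only candidates, preferring direct sums, until no terminal node has a proper candidate. Then make three tests.
\begin{itemize}
\item[(1)] Is the action of $A$ on the leaves faithful?
\item[(2)] If the blocks are lines, does a spanning vector of one of them have a faithful orbit of length at most $n^3$?
\item[(3)] For each block $B$, take the least $F$-subspace $B^\circ$ of $\End(V)$ that contains $1$ and, after extending scalars, contains the preimage of $B$. Join two such spaces if they do not commute elementwise. Does this graph have at least two components?
\end{itemize}
If (3) succeeds, the components generate pairwise commuting non-scalar algebras permuted by $A$. Either they generate a proper subalgebra, or $\End(V)$ is their tensor product. In both cases we obtain a reduction. It remains to show that some test succeeds unless $M$ is nonabelian simple. By (1), we may assume that $M$ fixes all leaves.

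Suppose that $M$ is abelian. On a sum of two or more character lines, $M$ is projectively nontrivial and has a commutative centraliser algebra. By Lemma~\ref{lem:cand}, a direct sum reduction is then available. The summands are again sums of character lines. Hence each block is spanned by the image of a lift $e$ of a non-identity element of $M$. The conjugates of $e$ are lifts of elements of $M$ with the same $n$th power as $e$, so they number at most $n^3$. As $M$ moves $e$, test (2) succeeds.

Now suppose that $M=T_1\times\dots\times T_k$ with $k\ge2$. Since $M$ is perfect, $\End(V_j)/F$ is the full fixed space of $\prod_{i\ne j}T_i$ in $\End(V)/F$, and $T_j$ fixes no non-zero vector in it. Choose $S$ of a type occurring in the socle of $\bigoplus_j\End(V_j)/F$. On each $M$-composition factor of $S$, exactly one $T_j$ acts nontrivially. By Lemma~\ref{lem:cand}, $M$ is projectively trivial or absolutely irreducible on each leaf. So each leaf, and hence each block, is an outer tensor product of modules for the covering groups of the $T_j$. It follows that only one $T_j$ acts nontrivially on a given block $B$, and then $B^\circ\subseteq\End(V_j)$. Every $j$ occurs, so test (3) succeeds.
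\end{proof}

A reduction tree obtained by applying Proposition~\ref{prop:red} for as long as it gives reductions will be called \emph{complete}. We say that a terminal group $A$ is \emph{solved} if
\begin{itemize}
\item[(S1)] we have a known faithful action of $A$, or
\item[(S2)] $A$ is almost simple, its socle $T$ is of Lie type in characteristic $p$, and we can evaluate, in both directions, an isomorphism from $T$ to its standard copy.
\end{itemize}
In case (S2) we can test membership in $T$, so the action of $A$ on the cosets of $T$ is known.

Suppose that $A$ is almost simple with socle $T$. Given $1\ne a\in A^{(i)}$, spinning finds a conjugate not commuting with $a$, and hence a non-identity element of $A^{(i+1)}$. As $A/T$ is soluble of derived length at most $3$, we can find $t\in T$ with $t\ne1$. Spinning $t$ gives generators for a subgroup $T_0\le T$ with the same enveloping algebra as $T$ on $\bigoplus_{j\le c}\End(V)^{\otimes j}$. Thus we can compute with the $T$-module structure of this space before we have generators for $T$. We keep the notation $t$ and $T_0$.

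\section{Alternating groups and natural modules}\label{sec:alt}

In this section and the next, $A\le\PGL(V)$ is almost simple with absolutely irreducible socle $T$. Fix a large constant $d_0$. An alternating group of degree at least $d_0$, or a classical group whose natural module has dimension at least $d_0$, is called \emph{large}. We regard odd-dimensional orthogonal groups in characteristic $2$ as symplectic groups.

Suppose that $T$ is of Lie type in characteristic $p$, and let $\g$ be the Lie algebra of the corresponding simply connected group. By Steinberg's theorems \cite{St}, $V\otimes\overline F$ is a tensor product of Frobenius twists of restricted irreducible modules. These are irreducible for $\g$, by Curtis's theorem \cite[II.3.15]{Jantzen}. Therefore
\begin{equation}\label{eq:lie}
\text{the images of the $T$-maps $\g^{(p^i)}\to\End(V\otimes\overline F)$ generate this algebra.}
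\end{equation}
In particular, a twist of a nontrivial composition factor of $\g$ occurs in $\End(V\otimes\overline F)$. Randomised methods for passing from such a module to the natural module are known; see \cite{MOS}. We search instead for an invariant multiplication.

\begin{lemma}\label{lem:alg}
Let $T$ be a large alternating group $\Alt(k)$, or a large classical group in characteristic $p$. Then $\End(V\otimes\overline F)$ has a $T$-composition factor $U$ such that $R=\bigoplus_{j\le c}U^{\otimes j}$ has the following properties.
\begin{itemize}
\item[(a)] In the alternating case, $R$ contains a nontrivial transitive permutation module of degree at most $k^6$. In the classical case, $R$ contains $\End(W)$, for some Frobenius twist $W$ of the natural module.
\item[(b)] The fixed spaces of $T$ on $R^{\otimes2}$ and $R^{\otimes3}$ have bounded dimension.
\end{itemize}
\end{lemma}

\begin{proof}
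\emph{Alternating case.} Let $Z$ be the span of the $T$-conjugates of a lift of a $3$-cycle. Then $[Z,T]$ is non-zero, and is spanned by vectors each fixed by a subgroup $\Alt(k-6)$. It has no trivial quotient, since $T$ is perfect. Let $U$ be a simple quotient of it.

Choose $0\ne v\in U$ and a set $J$ of points, of least possible size $j$, such that $v$ is fixed by the alternating group on the complement of $J$. Then $1\le j\le6$, and by minimality the stabiliser of $v$ preserves $J$. So each $\omega$ in the orbit $\Delta=vT$ has a well-defined support $J(\omega)$, and at most $j!$ vectors share a support.

Let $g=(a,b,b')$ with $a\in J$ and $b,b'\notin J$. Then $vg\ne v$. For a suitable linear form $f$, the function $\omega\mapsto f(\omega g-\omega)$ is non-zero at $v$, and vanishes unless $J(\omega)$ meets $\{a,b,b'\}$. Multiply these functions over $j+1$ disjoint pairs $\{b,b'\}$ and over all $a\in J$. The product is non-zero at $v$, and vanishes unless $J(\omega)=J$. At most $j!$ further affine factors isolate $v$. So polynomials of bounded degree give all functions on $\Delta$, and dually the permutation module on $\Delta$ embeds in $R$.

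Irreducible modules for $\Sym(k)$ are self-dual, so $U^*$ also has a non-zero vector fixed by some $\Alt(k-6)$. Hence bounded tensor powers of $R^*$ are quotients of permutation modules with boundedly many orbits. This gives (b).

\emph{Classical case.} Put $\mathfrak o=\End(W)$ in type $A$, and $\mathfrak o=\{a-a^*:a\in\End(W)\}$ otherwise, where $*$ is the adjoint for the form. Let $\fu=[\mathfrak o,\mathfrak o]$. The nontrivial composition factors of $\g$ are $\fu/(\fu\cap\overline F)$ and, in type $C$ with $p=2$, a twist of the natural module \cite{Hiss}. By \eqref{eq:lie} we may take $U=\fu/(\fu\cap\overline F)$ or, in this last type, $U=W$. Both modules are self-dual, and in the second case $\End(W)\cong U^{\otimes2}$.

In the first case the commutator is a well-defined map $U\otimes U\to\End(W)$. In a standard basis its image contains the $E_{ij}$ with $i\ne j$ in type $A$, and the root vectors $E_{ij}\pm E_{-j,-i}$ with $i\ne\pm j$ otherwise. Products of two of the latter give all $E_{ij}$ with $i\ne\pm j$. In every type, products of four commutators therefore span $\End(W)$. So $\End(W)$ is a quotient of $U^{\otimes8}$, and by duality a submodule.

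Finally, $U$ is $W$ or a quotient of $\End(W)^{\otimes2}$. The classical group contains an alternating group that permutes a basis of $W$, and the dual basis, through at most two natural orbits and two fixed points. So (b) follows as before.
\end{proof}

\begin{proposition}\label{prop:alt}
\begin{itemize}
\item[(a)] If $T$ is a large alternating group, we can find a known faithful action of $A$.
\item[(b)] If $T$ is a large classical group of dimension $d$ in characteristic $p$, we can find an extension $F'$ and a computable embedding $T\to\PGL_d(F')$.
\end{itemize}
\end{proposition}

\begin{proof}
We try each composition factor $U$, and each value of $k$ or $d$ up to $n+2$. Take unknowns $\phi\in\Hom_T(R^*,R)$ and $\nu\in\Hom_T(R^*\otimes R^*,R)$. By Lemma~\ref{lem:alg}(b) these involve boundedly many variables. We require that $\phi(x)\cdot\phi(y)=\nu(x\otimes y)$ be a well-defined associative product on $\cA=\phi(R^*)$, and that $T$ act nontrivially on $\cA$. For (a) we also require that $\cA$ be commutative, of dimension at most $k^6$, with non-degenerate trace form. For (b) we require that $\dim\cA=d^2$ and that the natural map $\cA\otimes\cA^{\rm op}\to\End(\cA)$ be bijective.

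The modules in Lemma~\ref{lem:alg}(a) are self-dual, so they are quotients of $R^*$, and they carry such products. Hence Lemma~\ref{lem:few}(b) finds a solution.

In case (b) we identify $\cA$ with a full matrix algebra, on which $T$ acts by inner automorphisms. In case (a) we find, over an extension field, a primitive idempotent $e$ moved by $T$. Its stabiliser $T_e$ is proper and nontrivial. The annihilator of $e$ in the enveloping algebra of $T$ on $\bigoplus_{j\le c}\End(V)^{\otimes j}$ contains $h-1$ exactly when $h\in T_e$. So it is normalised by $T_e$ but not by $T$. Its orbit under conjugation by $A$ is faithful, and has length at most $2k^6$.
\end{proof}

\section{Groups of Lie type in the defining characteristic}\label{sec:lie}

The standard copy of $T$ is $\widehat T=O^{p'}(\bG^\sigma)$, where $\bG$ is simple of adjoint type and $\sigma$ is a standard Steinberg endomorphism. A large classical group is realised on its natural projective module. In bounded rank we need an effective form of the Lang--Steinberg theorem. Cohen and Murray \cite{CM} gave a Las Vegas algorithm for Lang's theorem; the one below is deterministic.

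Call an algebraic group or a morphism \emph{bounded} if it is given by polynomials of bounded degree in boundedly many variables. Identity components, radicals, normalisers, centralisers and adjoint semisimple quotients of bounded groups are bounded, uniformly in $p$ (see \cite[\S1]{LP}). So Lemma~\ref{lem:few} computes them. A Steinberg endomorphism $\tau$ is \emph{explicit} if it is given as a bounded morphism composed with a power of the $p$th power map, and $\tau^k$ is the Frobenius map of a given field $F$, with $k$ and $\log|F|$ polynomial. We enlarge $F$ by a bounded degree whenever convenient.

\begin{lemma}\label{lem:lang}
Let $\bS$ be a bounded torus with an explicit Steinberg endomorphism $\tau$, or let $\bS$ be the standard Borel subgroup of $\bG$, of bounded rank, with $\tau=\sigma$. If $s\in\bS(F)$ and $s\,\tau(s)\cdots\tau^{k-1}(s)=1$, then we can solve $x^{-1}\tau(x)=s$.
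\end{lemma}

\begin{proof}
Solutions exist by the Lang--Steinberg theorem, and they all lie in $\bS(F)$ by the condition on $s$. For a torus we may assume that $\bS(F)=(F^*)^l$, with $\tau$ acting by an integer matrix. On the part of this group of order prime to $k$, a solution is $\prod_{j<k}\tau^j(s)^{j/k}$. The other Sylow subgroups belong to primes at most $k$. In them we find generators by repeated extraction of roots, compute logarithms by the Pohlig--Hellman method, and solve linear congruences.

For the Borel subgroup, first solve the equation modulo the unipotent radical. Then descend a $\sigma$-stable central series with connected elementary abelian factors. On each factor the equation is $\F_p$-linear.
\end{proof}

\begin{lemma}\label{lem:borel}
If $\tau$ is an explicit Steinberg endomorphism of a connected bounded group $\bH$, then we can find a $\tau$-stable Borel subgroup.
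\end{lemma}

\begin{proof}
We use induction on $\dim\bH$. Pass to the adjoint semisimple quotient, and then to one simple factor in each $\tau$-orbit, with the corresponding power of $\tau$. So we may assume that $\bH$ is simple and adjoint.

It suffices to find a proper connected $\tau$-stable subgroup that is not a torus. Induction gives a $\tau$-stable Borel subgroup of it, with unipotent radical $\mathbf U\ne1$. Replace $\mathbf U$ repeatedly by the unipotent radical of $N_{\bH}(\mathbf U)$. By the Borel--Tits theorem, the final normaliser is a proper parabolic subgroup. It is $\tau$-stable, and we apply induction to it.

Suppose first that $\tau$ is an automorphism composed with the $r$th power map. If $r$ is bounded, use Lemma~\ref{lem:few} directly. If $\bH=\PGL_2$, then $\tau$ acts semilinearly on $2\times2$ matrices, and a zero divisor in the fixed algebra gives a $\tau$-stable Borel subgroup.

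Otherwise consider the $\F_r$-form of the Lie algebra of $\bH$ fixed by $\tau$. As $\bH$ is adjoint, its Lie algebra has regular semisimple elements, and these are the points at which a certain polynomial of bounded degree is non-zero. So we can find one in the $\F_r$-form. Its connected centraliser $\bS$ is a $\tau$-stable maximal torus. The automorphisms of $\bH$ inverting $\bS$ are involutions, and form a $\tau$-stable coset of $\bS$. By Lemma~\ref{lem:lang} we can find one, $\iota$, commuting with $\tau$. We claim that $C_{\bH}(\iota)^\circ$ is not a torus. For odd $p$ its dimension is the number of positive roots, which exceeds the rank. For $p=2$, the map $\iota$ preserves a Borel subgroup \cite[7.2]{St2}, and hence its highest root subgroup, on which it acts as $\pm1=1$.

In the remaining cases $\tau$ is of Suzuki or Ree type. The argument above applies to $\tau^2$, and gives a $\tau^2$-stable maximal parabolic subgroup $\bP$. Then $(\bP\cap\tau\bP)^\circ$ is proper and $\tau$-stable. Its dimension is at least $2\dim\bP-\dim\bH$, the dimension of a Levi factor, which exceeds the rank.
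\end{proof}

\begin{proposition}\label{prop:lie}
If $T$ is of Lie type in characteristic $p$ and $|T|$ exceeds a suitable constant, then we can solve $A$ as in {\rm(S2)}.
\end{proposition}

\begin{proof}
Assume at first that we know $\widehat T$, and that the choices below, of which there are polynomially many, are made correctly.

\emph{Step 1: a computable isomorphism $\pi:T\to\widehat T$.} Suppose that $T$ is a large classical group. The representation in Proposition~\ref{prop:alt}(b) is the natural one, up to an automorphism \cite[5.4.11]{KL}. Commutators of lifts lie in the corresponding quasisimple linear group. By spinning a non-scalar one under $T_0$, we obtain an absolutely irreducible subgroup of that group. If $\F_r$ is the field of the natural module, then the $\F_r$-span of this subgroup is a full matrix algebra, and we identify it with $M_d(\F_r)$. Linear equations give the invariant form, if there is one. We can then find a standard basis, the required quadratic equations being solved as in \cite{vdW}. This gives $\pi$.

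Now let the rank be bounded. By \eqref{eq:lie}, some composition factor $U$ of $\End(V\otimes\overline F)$ corresponds, under some isomorphism $T\cong\widehat T$, to a nontrivial composition factor $\psi:\bG\to\GL(U_0)$ of $\g$. The map $\psi$ is injective on points. By Lemma~\ref{lem:few} we find a linear isomorphism $U\to U_0$ carrying $T_0$ into $\psi(\bG)$. It carries all of $T$ into $\psi(\bG)$, since $T_0$ and $T$ satisfy the same equations of bounded degree. So we obtain $\pi:T\to\bG$.

As $|T|$ is large, $\widehat T$ lies in no proper bounded subgroup of $\bG$ \cite[\S3]{LP}. Hence $\psi(\bG)$ is the only one of its conjugates containing $\psi(\widehat T)$. Our linear isomorphism therefore differs from one carrying $T$ onto $\psi(\widehat T)$ by an element normalising $\psi(\bG)$. After composing $\pi$ with a graph automorphism, we may assume that $\pi(T)$ is conjugate to $\widehat T$ in $\bG$.

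Thus there is $h\in\bG$ such that $\tau(x)=h\sigma(x)h^{-1}$ fixes $\pi(T)$ elementwise. Since $\pi(T_0)$ has trivial centraliser, it determines $h$, and we find $h$ by Lemma~\ref{lem:few}. Choose $F$ to contain the entries of $h$ and $\pi(T_0)$, and so that its Frobenius map is a power $\sigma^k$. Then $\tau^k=\sigma^k$, again because the centraliser is trivial. By Lemma~\ref{lem:borel} we may conjugate $\pi$ so that the standard Borel subgroup is $\tau$-stable. Now $h$ lies in that subgroup, and Lemma~\ref{lem:lang} solves $x^{-1}\sigma(x)=h$. Conjugation by $x^{-1}$ carries $\pi(T)$ onto $\widehat T$.

\emph{Step 2: generators for $T$.} An element $a\in A$ lies in $T$ if and only if it preserves the subspaces, and the multiplication if any, used to define $\pi$, and the formula for $\pi(a)$ gives an element of $\widehat T$. Indeed, $a$ then acts on a faithful $T$-module like some $b\in T$, so $ab^{-1}\in C_A(T)=1$. We can therefore enumerate $A/T$ and find Schreier generators for $T$.

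\emph{Step 3: the inverse $\rho$ of $\pi$.} Using these generators, compute the $T$-maps $f$ in \eqref{eq:lie}. For $g\in\widehat T$, the element $\rho(g)$ is the unique projective transformation satisfying $f(x)^{\rho(g)}=f(xg)$ for all $f$ and $x$. These conditions are linear in a matrix for $\rho(g)$.

\emph{Step 4: removing the assumption.} Run Steps 1--3 for every possible $\widehat T$ and all choices. Accept a run only if the following three conditions hold. First, the images of the maps $f$ generate the full matrix algebra. Second, the equations of Step 3 can be solved for a set of root elements generating $\widehat T$; then $\rho$ is a homomorphism. Third, $\rho(\pi(y))=y$ when $y$ is $t$, or the image under $\rho$ of one of these root elements, or a conjugate of such an image by a generator of $A$.

In an accepted run, $\rho(\widehat T)$ contains $t$ and is normalised by $A$, so it contains $T$. The correct run is accepted. Hence an accepted run with $|\widehat T|$ least has $\rho(\widehat T)=T$ and $\pi=\rho^{-1}$.
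\end{proof}

\section{Soluble normal subgroups}\label{sec:sol}

Let $Q=\la\Sigma\ra$ be a finite group, and let $\mathcal R$ be a set of relations that hold in $Q$. We call $(\Sigma,\mathcal R)$ a \emph{$D$-presentation} if the following holds whenever $E/M=Q$, with $M$ elementary abelian of order dividing $p^D$: every lift of $\Sigma$ to $E$ that satisfies $\mathcal R$ generates a complement to $M$. Every presentation is a $D$-presentation. A $D$-presentation is \emph{effective} if it has polynomial length, $|Q|$ is known, and we can write any given element of $Q$ as a word in $\Sigma$.

\begin{lemma}\label{lem:ext}
Let $N\trianglelefteq Q$. From effective $D$-presentations of $N$ and $Q/N$, with preimages in $Q$ of the generators of $Q/N$, we obtain one of $Q$.
\end{lemma}

\begin{proof}
Take the usual relations for an extension: those of $N$, those giving the conjugates of the generators of $N$, and those giving the values in $N$ of the relators of $Q/N$. Let $E_1$ be generated by a lift satisfying them. The lifted generators of $N$ generate a normal subgroup $N_1$ of $E_1$ with $N_1\cap M=1$. Apply the hypothesis on $Q/N$ to $E_1/N_1$. This gives $E_1\cap M=1$.
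\end{proof}

\begin{lemma}\label{lem:pres}
With the logarithm oracle, we can find an effective $D$-presentation of a standard copy $\widehat T$ in characteristic $p$, in time polynomial in $D$ and $\log|\widehat T|$.
\end{lemma}

\begin{proof}
Let $B=UH$ and $N$ form the standard $BN$-pair, with simple root groups $U_\alpha$ and reflection representatives $n_\alpha$. The Chevalley relations and logarithms give presentations of polynomial length for $B$ and $N$. Bruhat normal forms, and hence words, are found by Gaussian elimination in the large classical groups and by Lemma~\ref{lem:few} otherwise. Add the relations for conjugating generators of $U\cap U^{n_\alpha}$ by $n_\alpha$. For $1\ne u\in U_\alpha$ there is also a relation
\begin{equation}\label{eq:bruhat}
n_\alpha^{-1}un_\alpha=b\,n_\alpha w\qquad(b\in U_\alpha H,\ w\in U_\alpha).
\end{equation}
With all of these relations we would have a presentation, since $\widehat T$ is the amalgam of $N$ and the parabolic subgroups $\la B,n_\alpha\ra$ \cite[II.1.7]{Serre}.

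The group $L=\la U_\alpha,H,n_\alpha\ra$ has a subgroup $\Lambda$ isomorphic to $\SL_2(r)$, $\PSL_2(r)$ or ${}^2B_2(r)$, where $|U_\alpha|\le r^3$, whose root groups lie in $U_{\pm\alpha}$ and whose split torus lies in $H$. For type ${}^2A_2$ use the centres of the root groups, and for type ${}^2G_2$ use the centraliser of the involution in $H$. If $r\le D+3$, we include all the relations \eqref{eq:bruhat}. Otherwise we include just one, with $v=u^{n_\alpha}\in\Lambda$, and hence also $w\in\Lambda$. We must show that a lift to $E$ satisfying our relations satisfies the omitted ones.

The lift gives a complement over $U_\alpha H$. Now $U_\alpha$ is a Sylow $p$-subgroup of $L$ with normaliser $U_\alpha H$, and it meets its other conjugates trivially. So the extension splits over $L$ by Gasch\"utz's theorem, and the restriction $H^1(L,M)\to H^1(U_\alpha H,M)$ is surjective. Hence some complement over $L$ contains the lifted $U_\alpha H$. Identify this complement with $L$.

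The lift of $n_\alpha$ is $n_\alpha s$ for some $s\in M$, and it suffices to prove that $s=0$. The relations of $N$ show that $H$ fixes $s$. The included relation \eqref{eq:bruhat} becomes
\begin{equation}\label{eq:triangle}
s=sv+sw.
\end{equation}
If $s\ne0$, pass to a simple quotient of the $\overline\F_p\Lambda$-module generated by $s$. It has dimension less than $r$, and the image of $s$ is non-zero. We claim that $sv-s$ and $sw-s$ have no component fixed by the split torus of $\Lambda$. Then \eqref{eq:triangle} gives $s=2s$, a contradiction.

For $\SL_2(r)$ the module is not the Steinberg module, so its weights have absolute value less than $r-1$. The fixed space of the torus is therefore the zero weight space. The claim follows, since $w-1$ raises weights and $v-1$ lowers them.

For ${}^2B_2(r)$, with $r=2^e$, the module is a tensor product of $j$ twists of the natural module, where $4^j<2^e$. The natural module has weights $\pm1,\pm(\theta+1)$ modulo $r-1$, with $\theta=\sqrt{2r}$. Each positive difference of these is a sum of at most two powers of $2$. So $w-1$ and $v-1$ change weights by $\pm$ a non-empty sum of at most $2j<e$ powers of $2$. No such sum is divisible by $2^e-1$.
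\end{proof}

The linear equations in the next proof are of the kind used to find complements in soluble groups \cite{CNW}. Here the kernel is one of the unknowns.

\begin{lemma}\label{lem:descent}
Let $Q=E/M$ have an effective $D$-presentation $(\Sigma,\mathcal R)$, where $M$ is an explicitly given $\F_p$-space of dimension at most $D$. Suppose that we can compute in $E$ and have a lift of $\Sigma$. If $G=\la X\ra\le E$ and $GM=E$, then we can find $G\cap M$ and a lift of $\Sigma$ to $G$.
\end{lemma}

\begin{proof}
Write each $x\in X$, modulo $M$, as a word $w_x$ in $\Sigma$. We maintain a submodule $M_1$ and a lift $\hat\Sigma$ such that $M_1$ contains the values on $\hat\Sigma$ of all relators and of all expressions $x^{-1}w_x$. Initially $M_1=M$. The group $E_1=\la\hat\Sigma\ra M_1$ contains $G$. By the definition of a $D$-presentation, $E_1\cap M=M_1$.

Multiplying the lifts by elements $m_y\in M_1$ $(y\in\Sigma)$ changes each value $z$ to $z+\sum_ym_ya_{z,y}$. Here $a_{z,y}\in\F_pQ$, and its action on a module can be computed along the straight-line program. For each composition factor $S$ of $M_1$, solve the linear system
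\[
f(z)+\sum_y s_ya_{z,y}=0\quad\text{for all }z,\qquad f\in\Hom_Q(M_1,S),\quad s_y\in S.
\]
If a solution has $f\ne0$, choose $m_y\in f^{-1}(s_y)$, change the lift, and replace $M_1$ by $\ker f$. This can happen at most $D$ times.

If $G\ne E_1$, then there is such a solution. Indeed, take $f$ vanishing on the proper submodule $G\cap M$ of $M_1$, and take the $m_y$ so that the new lifts lie in $G$. So the process ends with $G=E_1$.
\end{proof}

\begin{proposition}\label{prop:assemble}
Let $G=\la X\ra\le\GL_n(q)$. Regard each composition factor of $\F_q^n$ as a module over its endomorphism field. Suppose that each has a reduction tree whose terminal groups are solved.
\begin{itemize}
\item[(a)] We can name the nonabelian composition factors of $G$.
\item[(b)] With the logarithm oracle, we can find an effective $D$-presentation of $G$, where $D=n^2\log_pq$. The oracle is not needed if we allow time polynomial also in the largest prime divisor of $|G|$.
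\item[(c)] Suppose that all terminal groups satisfy {\rm(S1)}. Then, within the latter time bound, we can find orders, derived subgroups and Sylow subgroups of given subgroups of $G$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $G_1$ be the group induced on the sum of the composition factors. To each leaf $i$ attach a set $\Delta_i$, namely a translate of the faithful action in (S1) or of the action on the cosets of the socle in (S2). Then $G_1$ has a known action on the disjoint union $\Delta$ of these sets. Let $N$ be its kernel.

On a leaf $i$, the group $N$ is either projectively trivial or induces exactly the socle $T_i$ of a group satisfying (S2). Let $I$ be the set of leaves of the second kind. It is the union of the orbits containing a leaf on which some normal generator of $N$ is projectively nontrivial, so we can find it. For $i\in I$, let $\widetilde T_i$ be the quasisimple linear lift of $T_i$, acting trivially on all other summands and tensor factors. Let $Z$ be the group of transformations that are scalar on each block. These groups commute with one another, and $N\le Z\prod_{i\in I}\widetilde T_i$.

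The image of $N$ in $\prod T_i$ is subdirect. So it is a product of diagonal subgroups, one for each class of a partition of $I$. Let $G_{ij}$ be the stabiliser of a point of $\Delta_i$ and a point of $\Delta_j$. We can find generators for it. Its image in $T_i\times T_j$ contains and normalises that of $N$, and a diagonal subgroup is self-normalising. So $i$ and $j$ are in the same class if and only if the image of $G_{ij}$ is diagonal.

To test this, let $U_0$ be a nontrivial composition factor of $\g$. The image is diagonal exactly when $T_i\cong T_j$ and the two actions of $G_{ij}$ on $U_0$ are equivalent after twisting one by a product of field and graph automorphisms. The intertwining matrix lets us evaluate the isomorphism $T_i\to T_j$, because an element of $\widehat T$ can be recovered from its action on $U_0$. In bounded rank this follows from Lemma~\ref{lem:few}. For a large classical group, take $U_0=\fu/(\fu\cap\overline F)$ and use the commutator map of Lemma~\ref{lem:alg}.

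The nonabelian composition factors of $G$ are those of the permutation group $G_1/N$, together with one $T_i$ for each class. This proves (a).

For each class, multiply together the unipotent lifts of corresponding root elements of the $T_i$. These products generate an image of the simply connected group. Let $L$ be the product of these images. Then $NZ=LZ$, so $L=N'\le N$ and $N=(N\cap Z)L$. The group $L\cap Z$ is generated by the images of the centres of the simply connected groups, and these are known words in root elements. Write each normal generator of $N$ as $zl$, with $z\in Z$ and $l\in L$. Then $N\cap Z$ is generated by $L\cap Z$ and the conjugates of these elements $z$. Logarithms and integer linear algebra give this abelian group, with a presentation. Lemmas~\ref{lem:ext} and~\ref{lem:pres}, applied to the series $1\le N\cap Z\le N\le G_1$, now give an effective $D$-presentation of $G_1$.

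Let $\mathcal B$ be the algebra of block triangular matrices for the composition series, and let $\mathcal J$ be its radical. Let $G_k$ be the image of $G$ in $\mathcal B/\mathcal J^k$. The preimage of $G_k$ in the units of $\mathcal B/\mathcal J^{k+1}$ has kernel $M\cong\mathcal J^k/\mathcal J^{k+1}$, and $G_{k+1}$ supplements $M$. Lemmas~\ref{lem:descent} and~\ref{lem:ext} take us from $G_k$ to $G_{k+1}$. Each step adds at most $D$ generators, and writing a word calls the previous level only once. So the total cost is polynomial. Finally $G_n=G$.

Logarithms were needed only in $N\cap Z$ and in tori of the standard copies. All primes involved divide $|G|$. So root extraction and the Pohlig--Hellman method can replace the oracle within the stated time. This proves (b).

In (c) the set $I$ is empty, and the argument applies to every subgroup of $G$, with the same $\Delta$. It gives orders and membership tests, and hence normal closures and derived subgroups. It also gives a normal series with a permutation group at the top and, after refinement, elementary abelian factors below. A Sylow $\ell$-subgroup of the top is lifted through these factors in turn. We adjoin a factor of $\ell$-power order, and for any other factor we find a complement by linear equations.
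\end{proof}

\section{Good subgroups of classical groups}\label{sec:good}

We now construct permutation actions of classical groups in any characteristic. Beals and Babai \cite{BeB} found such actions by a Las Vegas algorithm.

\subsection{Generation by members of a list}

Let $\Omega$ be a quasisimple classical group whose natural module $W$ has sufficiently large dimension $d$ over a field $\F_r$ of characteristic $\ell$. Put $w=|W|$, and fix a large constant $c_0$. Let $Y$ be a list of elements generating $\Omega$, with the following property:
\begin{itemize}
\item[$(*)$] a random member of $Y$ maps any tuple of at most $c_0$ vectors of $W$, or of $W^*$, to each tuple in its $\Omega$-orbit with probability between $\frac13$ and $3$ times the uniform probability.
\end{itemize}
By Witt's lemma, the orbit of $k\le c_0$ independent vectors has length at least $w^{0.95k}$. Call $L\le\Omega$ \emph{good} if one of the following holds.
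\begin{itemize}
\item[(G1)] $L$ contains an $\ell$-group $K$ that has a unique maximal submodule, has a unique submodule of each dimension at most $6$, and induces the full unitriangular group on the one of dimension $6$.
\item[(G2)] $L$ contains an element $x$ of prime order that is irreducible on a subspace $W_x$ of dimension at least $0.8d$. Also $L$ has a nonabelian simple section that is not a section of $\Sym(d)$, or of any $\GL_k(s)$ with $s$ a power of $\ell$ and $s^k\le w^{1/2}$.
\end{itemize}

\begin{lemma}\label{lem:gen}
A good subgroup $L$ and boundedly many members of $Y$ generate $\Omega$.
\end{lemma}

\begin{proof}
We adjoin members of $Y$ to $L$ in stages, writing $L$ for the current group.

\emph{Class $\mathbf C_1$.} In case (G1), adjoin an element moving the minimal $K$-submodule out of the maximal one. Then $L$ is irreducible.

In case (G2), $W=W_x\oplus C_W(x)$, and an $x$-invariant subspace contains $W_x$ or lies in $C_W(x)$, as for the good elements of \cite{PSY}. The probability that $C_W(x)y\cap C_W(x)\ne0$ is at most $3w^{0.4-0.95}$, and the same holds in $W^*$. Adjoin $y$ for which both intersections are zero. Then a non-zero $L$-submodule contains $W_x$. Its annihilator lies in $C_{W^*}(x)$, and so is zero. Thus $L$ is irreducible.

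\emph{Class $\mathbf C_3$.} Let $E=\F_r(\alpha)\subseteq\End(W)$ be a field of prime degree $e$. An element normalising $E$ maps a pair $(v,v\alpha)$ to a pair $(v',v'\alpha')$, with $\alpha'$ a Galois conjugate of $\alpha$. So a random $y$ normalises $E$ with probability at most $3dw^{1-1.9}<w^{-0.8}$. The field $\End_L(W)$ has at most $d$ such subfields, so one more element makes $L$ absolutely irreducible.

Now if $L$ normalises $E$, then $C_L(E)$ is normal of index $e$. Its centraliser algebra has dimension at most $e$, and so equals $E$. Hence there are at most $|L:L'|$ such fields, and $|L:L'|\le w$ by \cite{AG}. After two more elements are adjoined, $L$ normalises none.

\emph{Classes $\mathbf C_2$, $\mathbf C_4$, $\mathbf C_5$, $\mathbf C_7$.} We claim that $L$ lies in no member of these classes for $\GL(W)$. In case (G2) the simple section shows this. Assume (G1). A tensor decomposition preserved by $K$ would give two $2$-dimensional submodules. If $K$ were defined over a proper subfield, it could not induce the full unitriangular group on its $6$-dimensional submodule.

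Let $W_1$ be the minimal $K$-submodule. If $K$ lies in a member of $\mathbf C_2$ or $\mathbf C_7$, then $W$ or $W/W_1$ has a submodule, of dimension at least $5$, that is a direct sum of two or more non-zero subspaces permuted by $K$. For $\mathbf C_7$, write $W=P^{\otimes k}$, conjugate $K$ so that $W_1=\la a^{\otimes k}\ra$, and take the $k$ copies of $P/\la a\ra$ in $W/W_1$.

The socle is simple, so $K$ is transitive on the summands. We may group them into $\ell$ summands permuted cyclically. In one of these take a subspace of dimension $j=\lceil5/\ell\rceil$ invariant under the stabiliser. Its translates span a submodule containing the $5$-dimensional one. On this span, $K$ induces a group of order at most $\ell r^{\ell j(j-1)/2}<r^{10}$. This is a contradiction, and the claim is proved.

By Aschbacher's theorem \cite{Asch}, the image in $\PGL(W)$ of any overgroup of $L$ now either lies in a member of $\mathbf C_6$, or is almost simple with an absolutely irreducible socle not realisable over a subfield.

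\emph{Class $\mathbf C_6$ and small members of $\mathbf C_9$.} Let $M\le\PGL(W)$. A random $y$ maps into $M$ with probability at most $3r|M|w^{-0.95c_0}$. The image $\bar L$ of $L$ has centraliser of order at most $d^2$. So if $\bar L$ has $k$ generators, it lies in at most $d^2|M|^k$ conjugates of $M$.

The members of $\mathbf C_6$ form boundedly many classes, and have order $2^{O(\log^2d)}$. If $\bar L$ lies in one, then $k=O(\log^2d)$, and $\bar L$ lies in at most $w$ of them. One more element avoids them all. Now $\bar L$ is almost simple, so $k\le3$ by \cite{DL}.

Consider the absolutely irreducible simple subgroups of order at most $w^3$. There are at most two simple groups of each order, and the number of irreducible modules for a covering group is at most its order. So these subgroups form $w^{O(1)}$ classes. Their normalisers have order at most $w^6$. If $c_0$ is large enough, one more element avoids all such normalisers that contain $\bar L$.

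\emph{The remaining groups.} By Liebeck's theorem (\cite{Liebeck}, \cite[5.2.4]{KL}), a socle of order greater than $w^3$ is $\Alt(d+1)$, $\Alt(d+2)$, or a classical group with natural module $W$. This leaves at most seven isomorphism types. If the socle of $\bar L$ is not the image of $\Omega$, adjoin a member of $Y$ that does not normalise it. The socle then increases strictly. After at most seven steps $\bar L$ is the image of $\Omega$, and so $L=\Omega$.
\end{proof}

We write $L^\infty$ for the last term of the derived series of $L$.

\begin{lemma}\label{lem:sylow}
Let $K$ be an $\ell$-subgroup of $\Omega$. Suppose that $K$ is a Sylow $\ell$-subgroup of $KL^\infty$ whenever $L$ is generated by $K$ and at most $14$ members of $Y$. Then $K$ is as in {\rm(G1)}.
\end{lemma}

\begin{proof}
Choose $K$-invariant subspaces $W_1<\dots<W_{12}$ with $\dim W_i=i$, totally singular if there is a form. Let $P$ be any submodule of dimension $k\le6$, and put $Z=P+W_{12}$. Let $R=W_{12}\cap P^\perp$, or $R=W_{12}$ in the linear case. Then $\dim R\ge6$.

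The group $Q=\{g\in\SL(Z):Z(g-1)\le R\}$ is perfect, is normalised by $K$, and can be generated by $14$ elements. Its elements are isometries of $Z$, so they extend to elements of $\Omega$. By $(*)$ they are induced by members of $Y$. Adjoin to $K$ members inducing generators of $Q$, obtaining a group $L$. Then $L^\infty$ induces $Q$ on $Z$. By hypothesis, the group induced by $K$ contains a Sylow $\ell$-subgroup of $Q$.

This Sylow subgroup is the stabiliser in $Q$ of a complete flag of $R$. Each of its invariant subspaces belongs to that flag or contains $R$. So $P$ and $W_k$ both equal the $k$-dimensional member of the flag, and $K$ induces the full unitriangular group on $W_6$. The uniqueness of the maximal submodule follows by taking perpendicular spaces or, in the linear case, by arguing in $W^*$.
\end{proof}

\subsection{Finding a permutation action}

Define the \emph{size} $\mu(T)$ of a nonabelian simple group $T$ as follows. It is $k$ for a large group $\Alt(k)$, and the order of the natural module for a large classical group. For all other $T$, the order $|T|$ is at most a fixed power of the largest element order. For these we put $\mu(T)=|T|^\varepsilon$, with $\varepsilon>0$ fixed so small that $\mu(T)$ is at most the square root of the largest element order. The same inequality holds for large alternating groups.

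\begin{proposition}\label{prop:perm}
Let $A\le\PGL(V)$ be almost simple with absolutely irreducible socle $T$. Given $m\ge\mu(T)$, we can find a faithful action of $A$, computable on all its elements, in time polynomial in $m$ and the input length.
\end{proposition}

\begin{proof}
Enumeration of up to $m^{2/\varepsilon}$ elements, and Proposition~\ref{prop:alt}(a), deal with all groups except the large classical ones. So let $T$ be large classical of characteristic $\ell$. We try each prime $\ell\le m$.

Let $z\in T$ be a long root element. The conjugates of a lift of $z$ span a submodule of $\End(V)$ of dimension at most $m^c$. So $\End(V)$ has an $A$-composition factor $V_0$, of dimension at most $m^c$, on which $t$ acts nontrivially. We regard $A$ as a subgroup of $\GL(V_0)$. Construct the list $Y_A$ of Lemma~\ref{lem:list} for subgroups of index at most $m^c$.

\emph{The algorithm.} We maintain an $\ell$-subgroup $K$ of $T$, initially trivial. In each round we do the following for every group $L$ generated by $K$ and at most $c$ members of $Y_A$.
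\begin{itemize}
\item[(1)] Enumerate up to $m^c$ conjugates of the enveloping algebra of $L$ on $V_0$. If they form a complete $A$-orbit on which $t$ acts nontrivially, return this action.
\item[(2)] Build complete reduction trees for $L$ on the composition factors of $V_0$. Call the algorithm recursively, with $m^{0.9}$ in place of $m$, on the unsolved terminal groups. If all calls succeed, use Proposition~\ref{prop:assemble}(c) to find a Sylow $\ell$-subgroup of $KL^\infty$. This lies in $T$, since $A/T$ is soluble.
\end{itemize}
At the end of the round, replace $K$ by the largest Sylow subgroup found, and discard redundant generators. Step (2) succeeds whenever all nonabelian simple sections of $L$ have size at most $m^{0.9}$.

\emph{Progress.} We show that in each round either $|K|$ increases or step (1) returns. Lift $K$ and $z$ to unipotent elements of the quasisimple classical group on the natural module $W_0$, and replace $Y_A\cap T$ by its full preimage. Let $H$ be the subgroup generated by the $\ell$-elements of the stabiliser of the flag $\mathrm{im}(z-1)\le\ker(z-1)$. It centralises $z$, has index $m^{O(1)}$, and contains a Sylow $\ell$-subgroup. So we may choose $z$ with $K\le H$.

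The group $H$ induces a quasisimple classical group $\Omega$ on $W=\ker(z-1)/\mathrm{im}(z-1)$, with kernel of order $m^{O(1)}$. Here $d=\dim W\ge\dim W_0-4$. By Lemma~\ref{lem:list}, the members of our list that lie in $H$ induce a list $Y$ that generates $\Omega$ and satisfies $(*)$.

Suppose that $|K|$ does not increase. Consider the groups $L\le H$ generated by $K$ and at most $14$ members of the list. If step (2) succeeds for all of them, then the image of $K$ in $\Omega$ is good, by Lemma~\ref{lem:sylow}.

Otherwise one of these groups $L$ has a simple section $S$ with $\mu(S)>m^{0.9}$. Element orders in $\GL(W_0)$ are less than $m$, so $S$ is a large classical group. It is a section of the image of $L$ in $\Omega$, since the kernel involves no large classical group. Its characteristic is $\ell$, for otherwise $\mu(S)\le d^{O(1)}$ by the theorems of Feit--Tits \cite{FT} and Landazuri--Seitz \cite[5.3.9]{KL}, whereas $m\ge2^d$. By Zsigmondy's theorem, $|S|$ is divisible by a primitive prime divisor of $\ell^f-1$ for some $f$ with
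\[
\ell^f\ge\mu(S)^{1-2/d_0}>m^{0.8}.
\]
An element of this order is irreducible on a subspace of $W$ of dimension at least $0.8d$. The prime does not divide $|\GL_k(s)|$ if $s$ is a power of $\ell$ and $s^k\le m^{1/2}$. The minimal permutation degree of $S$ exceeds $d$ \cite[5.2.2]{KL}, so $S$ is not a section of $\Sym(d)$. Thus the image of $L$ satisfies (G2).

In either case Lemma~\ref{lem:gen} shows that the round examines a group $L\le H$ inducing $\Omega$. Its image in $A$ is nontrivial and has index $m^{O(1)}$, so its enveloping algebra has $m^{O(1)}$ conjugates. This algebra commutes with $z$. If it were $T$-invariant it would contain $T$, which is impossible. Hence step (1) returns.

\emph{Running time.} We stop after $(\log_2m)^2\ge\log_2|T|$ rounds, and we do not recurse when $m<2^{d_0}$. A recursive call receives $m^{O(1)}$ generators, in dimension $m^{O(1)}$, over a field extension of degree $m^{O(1)}$. The number of such calls is polynomial in $m$ and the number of generators of $A$. At depth $j$ the parameter is $m^{0.9^j}$, and $\prod_jm^{0.9^j}\le m^{10}$. So the total number of calls, and the input length of each, are polynomial.
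\end{proof}

\section{Proofs of Theorems~\ref{thm:main}, \ref{thm:names} and~\ref{thm:small}}\label{sec:proof}

Let $G=\la X\ra\le\GL_n(q)$. Find the composition factors of $\F_q^n$, and use Proposition~\ref{prop:red} to build a complete reduction tree for each. An unsolved terminal group is almost simple, and its socle $T$ is absolutely irreducible of degree at most $n$.

Apply Proposition~\ref{prop:perm} to this group, with $m=(2n)^c$. By the lower bounds for projective degrees \cite[5.3.7, 5.3.9]{KL}, we have $\mu(T)\le m$ unless $T$ is of Lie type in characteristic $p$ and has order greater than the constant in Proposition~\ref{prop:lie}. So if no faithful action is returned, Proposition~\ref{prop:lie} applies. Thus all terminal groups can be solved without the logarithm oracle.

Proposition~\ref{prop:assemble}(a) now names the nonabelian composition factors. If $\PSL_n(q)$ is nonabelian simple, then $G\ge\SL_n(q)$ if and only if $\PSL_n(q)$ is one of them. Otherwise $n=1$ or $|\GL_n(q)|\le48$, and the question is trivial. This proves Theorem~\ref{thm:names}.

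With the logarithm oracle, Proposition~\ref{prop:assemble}(b) gives $|G|$, a generating list $\Sigma$ of $G$, and a procedure writing each element of $G$ as a word in $\Sigma$. Given $g\in\GL_n(q)$, run this procedure within its time limit, and accept $g$ if it returns a word whose value is $g$. This proves Theorem~\ref{thm:main}. Theorem~\ref{thm:small} follows from the second assertion of Proposition~\ref{prop:assemble}(b), with Berlekamp's algorithm in place of the factorisation oracle.

Finally, every answer of either oracle has a short certificate. Factorisations of polynomials and logarithms can be checked directly. A primitive element of a field $F$ is certified by the prime factorisation of $|F|-1$. Guessing the answers and their certificates, and running the algorithm, proves Corollary~\ref{cor:np}. \qed

\end{document}
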